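\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}_q}
\newcommand{\Osc}{\operatorname{Osc}_q}
\newcommand{\BMO}{\mathrm{BMO}}

\title{Pointwise Calder\'on--Zygmund Estimates for Degenerate and Singular Parabolic Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the system $\partial_tu-\dv(|\nabla u|^{p-2}\nabla u)=-\dv g$ for all $1<p<\infty$. We regard $g$ and the flux $|\nabla u|^{p-2}\nabla u$ as functions of $x$ with values in $L^q(dt)$, and prove that their mean oscillations satisfy the linear decay estimate of the elliptic theory. The estimate contains neither intrinsic cylinders nor a scaling deficit. It bounds the sharp maximal function of the flux pointwise by that of $g$, and it identifies $\BMO(L^q(dt))$ as a limit space of the parabolic Calder\'on--Zygmund theory. We also show that the flux inherits $L^q(W^{s,q})$ regularity from $g$ for all $s<\min\{1,2/q\}$. Finally, we extend the H\"older--Zygmund estimate to $p<2$, where it holds with a sharp logarithmic correction.
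\end{abstract}

\section{Introduction}

Let $n\ge2$, $N\ge1$ and $1<p<\infty$. This paper concerns $\R^N$-valued weak solutions of
\begin{equation}\label{eq}
\partial_tu-\dv A(\nabla u)=-\dv g,\qquad A(\xi)=|\xi|^{p-2}\xi .
\end{equation}
Throughout, $F=A(\nabla u)$ denotes the flux. It scales like $g$, and nonlinear Calder\'on--Zygmund theory asks which properties of $g$ it inherits.

For the stationary system, $F$ inherits higher integrability \cite{Iwa,DM} and bounded mean oscillation \cite{DM,DKS}. Breit, Cianchi, Diening, Kuusi and Schwarzacher \cite{BCDKS} derived these and many other results from one pointwise inequality between the sharp maximal functions of $F$ and $g$. For the scalar problem in the plane with $p\ge2$, fractional differentiability is inherited too \cite{BDW}.

For \eqref{eq}, higher integrability is due to Acerbi and Mingione \cite{AM} if $p>\frac{2n}{n+2}$. Smaller $p$ are treated in \cite{CNZ}, and data in non-divergence form in \cite{ABDM}. For H\"older estimates see \cite{Mis,KM12,BDGLS}. We are not aware of a parabolic counterpart of \cite{BCDKS} or \cite{BDW}. The obstacle is that the oscillation of $\nabla u$ decays only along cylinders whose shape depends on $u$. These cylinders then enter the statements, as they do in the potential estimates of \cite{KM14}.

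The limit case was taken up by Schwarzacher \cite{Sch}, who raised the problem of finding a suitable limit space. For $p\ge2$ and $g\in L^\infty(\BMO)$ he bounded mean oscillations over cylinders depending on $u$. He noted that $L^\infty(\BMO)$ is too small to contain $\nabla u$, and proved instead that $u$ is bounded in time with values in the Zygmund space $\mathcal C^1$. He left open the case $p<2$ and the case of Dini continuous data.

We show that the intrinsic geometry disappears if one integrates in time first. Let $I=(-\infty,T)$. A solution on $(0,T)$ with $u(0)=0$ is a solution on $I$ after extension by zero; for other initial data see Remark~\ref{rem:init}. For a ball $B\subset\R^n$ put
\[
\Osc(f;B)=\Big(\int_I\fint_B|f(y,t)-\langle f(t)\rangle_B|^q\,dy\,dt\Big)^{1/q},
\qquad M^\sharp_qf(x)=\sup_{r>0}\Osc(f;B_r(x)),
\]
where $\langle\cdot\rangle_B$ is the mean in space. We call $q$ \emph{admissible} if
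\[
q_*:=\max\Big\{p',\frac{n(2-p)}{2(p-1)}\Big\}<q<\infty,
\qquad\text{or if } p\ge2 \text{ and } q=p'.
\]
For $p\ge\frac{2n}{n+2}$, $q_*=p'$ is the energy exponent. For smaller $p$, $q_*$ is the threshold for the integrability of the flux that forces solutions of the homogeneous system to be Lipschitz.

\begin{theorem}\label{thm:main}
There is $\alpha=\alpha(n,N,p)\in(0,1)$ with the following property. Let $q$ be admissible and let $u$ solve \eqref{eq} on $B_R(x)\times I$. Then for $0<r\le R$
\begin{equation}\label{eq:main}
\Osc(F;B_r(x))\le c\Big(\frac rR\Big)^\alpha\Osc(F;B_R(x))
+c\int_r^R\Big(\frac r\rho\Big)^\alpha\Osc(g;B_\rho(x))\,\frac{d\rho}\rho ,
\end{equation}
where $c=c(n,N,p,q)$. If $u$ is a solution on $\R^n\times I$ and $F\in L^q(\R^n\times I)$, then
\begin{equation}\label{eq:sharp}
M^\sharp_qF(x)\le c\,M^\sharp_qg(x)\qquad\text{for every }x\in\R^n .
\end{equation}
\end{theorem}

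By Fubini's theorem, $\Osc(f;B)$ is the mean oscillation of the map $x\mapsto f(x,\cdot)\in L^q(I)$. So Theorem~\ref{thm:main} provides a limit space that is independent of the solution:
\[
g\in\BMO(B;L^q(I))\quad\Longrightarrow\quad|\nabla u|^{p-2}\nabla u\in\BMO_{\rm loc}(B;L^q(I)),
\]
with a linear estimate (Corollary~\ref{cor:bmo}). Here $F$ is assumed to lie in $L^q$, which for $p>\frac{2n}{n+2}$ is locally automatic by \cite{AM}. On bounded time intervals this space contains $L^\infty(\BMO)$. For linear singular integrals the vector-valued point of view goes back to \cite{BCP}, and for the heat equation BMO with an inner time integral is used in \cite{OS}.

The method also reaches the differentiability scale. Put $\bar q=\max\{2,p'\}$ and
\[
s_q=\min\Big\{1,\frac{2+\alpha(q-\bar q)_+}{q}\Big\},\qquad
[f]_{s,q;B}^q=\int_I\int_B\int_B\frac{|f(x,t)-f(y,t)|^q}{|x-y|^{n+sq}}\,dx\,dy\,dt .
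\]

\begin{theorem}\label{thm:diff}
Let $q$ be admissible, $0<s<s_q$, and let $u$ solve \eqref{eq} on $B_R\times I$. Then
\[
[F]_{s,q;B_{R/2}}\le c\,[g]_{s,q;B_R}+cR^{\frac nq-s}\Osc(F;B_R),\qquad c=c(n,N,p,q,s).
\]
\end{theorem}

In particular, for $p\ge2$ and $p'\le q\le2$ the flux inherits $L^q(W^{s,q})$ regularity for \emph{every} $s\in(0,1)$, in all dimensions. The case $s=0$ is \cite{AM}, and for $s=1$, $q=2$ see \cite{CM}. The intermediate estimates do not follow by interpolation, because $g\mapsto F$ is not linear.

Our last result concerns fixed times and settles the two cases left open in \cite{Sch}. It needs no initial condition.

\begin{theorem}\label{thm:zyg}
Let $u$ solve \eqref{eq} in a space-time cylinder, with $g\in L^\infty(\BMO)$ and with $F\in L^q_{\rm loc}$ for some admissible $q$. Then the following holds locally.
\begin{itemize}
\item[(a)] For all $t$ and small $y$,
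\[
|u(x+y,t)-2u(x,t)+u(x-y,t)|\le c\,|y|\,\big|\log|y|\big|^{\frac{(2-p)_+}{p-1}} .
\]
For $p<2$ the power of the logarithm cannot be lowered.
\item[(b)] If $g$ is Dini continuous in $x$, uniformly in $t$, then $\nabla u$ is continuous.
\item[(c)] There is $\gamma_0(n,N,p,q)>0$ such that $g\in L^\infty(C^\gamma)$ implies $F\in L^\infty(C^\gamma)$ for $0<\gamma\le\gamma_0$.
\end{itemize}
\end{theorem}

To prove Theorems~\ref{thm:main} and~\ref{thm:diff} we fix a ball and cover the time axis by intervals that are intrinsic for this ball. On each of them we compare $u$ with a $p$-caloric function, and then we sum. Only one radius is involved, so no nested family of cylinders is needed. The key point is that the sum is controlled by a single time integral (Lemma~\ref{lem:cover}). The comparison uses several known ideas: the exit time argument of \cite{AM}, linearization in the non-degenerate regime as in \cite{BCDKS}, and an $L^\ell$ comparison for small $p$ in the spirit of \cite{CNZ}.

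Section~\ref{sec:pre} fixes the notation and Section~\ref{sec:cal} treats $p$-caloric functions. Section~\ref{sec:bmo} contains the covering, the comparison and the proofs of the theorems. An elementary lemma is proved in the appendix.

\section{Preliminaries}\label{sec:pre}

Constants $c$ depend on $n,N,p,q$, and on a parameter $K$ where one is present. We write $a\sim b$ if $c^{-1}a\le b\le ca$. A solution on $B\times J$, with $J$ bounded, is a distributional solution
\[
u\in C(\bar J;L^2(B))\cap L^p(J;W^{1,p}(B)),\qquad g\in L^{p'}(B\times J).
\]
On $I$ we require this for every bounded subinterval. If $g=0$, the solution is called $p$-caloric. Subtracting a function of $t$ from $g$ does not change \eqref{eq}. We put $\delta_yf=f(\cdot+y)-f$ for $y\in\R^n$, and
\[
\osc(f;B)(t)=\Big(\fint_B|f(t)-\langle f(t)\rangle_B|^q\,dx\Big)^{1/q}.
\]
Replacing the mean by any other constant decreases this quantity by at most a factor $2$.

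For $z=(x,t)$ let
\[
Q^\lambda_r(z)=B_r(x)\times(t-\lambda^{2-p}r^2,t+\lambda^{2-p}r^2),\qquad \theta Q_r^\lambda=Q^\lambda_{\theta r},\qquad Q_1=Q^1_1(0).
\]
All cylinders and time intervals are cut off at the final time, which changes their measure by at most a factor $2$. The map
\begin{equation}\label{eq:scale}
u\mapsto\frac{u(x+r\,\cdot\,,t+\lambda^{2-p}r^2\,\cdot\,)}{r\lambda}
\end{equation}
takes solutions on $Q^\lambda_r(z)$ to solutions on $Q_1$, and divides $F$ and $g$ by $\lambda^{p-1}$. Put $\mu=\max\{p-2,\frac{n(2-p)}2\}$. Then $\mu<(p-1)q$ for admissible $q$. If $\lambda'\ge\lambda$ and $r'=r\min\{1,(\lambda'/\lambda)^{(p-2)/2}\}$, then
\begin{equation}\label{eq:fit}
Q^{\lambda'}_{r'}(z)\subset Q^\lambda_r(z),\qquad|Q^\lambda_r(z)|\le2(\lambda'/\lambda)^\mu|Q^{\lambda'}_{r'}(z)| .
\end{equation}

With $V(\xi)=|\xi|^{(p-2)/2}\xi$ we have the standard relations
\begin{equation}\label{eq:hammer}
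\begin{aligned}
|A(\xi)-A(\eta)|&\sim(|\xi|+|\xi-\eta|)^{p-2}|\xi-\eta|,\\
(A(\xi)-A(\eta))\cdot(\xi-\eta)&\sim|V(\xi)-V(\eta)|^2\sim(|\xi|+|\xi-\eta|)^{p-2}|\xi-\eta|^2 .
\end{aligned}
\end{equation}
For $P\in\R^{N\times n}$ and $\sigma>0$ define $e=e(P,\sigma)>0$ and $\lambda=\lambda(P,\sigma)$ by
\[
(|P|+e)^{p-2}e=\sigma,\qquad\lambda=|P|+e .
\]
Thus $e$ is the change of the gradient near $P$ that changes the flux by about $\sigma$. We write $Q_r(z;P,\sigma)=Q_r^{\lambda(P,\sigma)}(z)$. Its half height is $r^2e/\sigma$. After the scaling \eqref{eq:scale} it becomes $Q_1$, with $|P|+e=1$ and $\sigma=e$.

\begin{lemma}\label{lem:alg}
Let $e=e(P,\sigma)$ and $K\ge1$.
\begin{itemize}
\item[(a)] $|\xi-P|\le ce\big(1+(|A(\xi)-A(P)|/\sigma)^{p'}\big)$ for all $\xi$.
\item[(b)] If $|\xi-P|\le Ke$, then $|A(\xi)-A(P)|\le c\sigma$, and $e(\xi,\sigma')\sim e$ for $\frac\sigma2\le\sigma'\le\sigma$.
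\item[(c)] If $|\xi-P|,|\eta-P|\le Ke$, then
\[
\frac{|A(\xi)-A(\eta)|}\sigma\le c\Big(\frac{|\xi-\eta|}e\Big)^{\min\{1,p-1\}},\qquad
\Big(\frac{|A(\xi)-A(\eta)|}\sigma\Big)^{\bar q}\le c\,\frac{|V(\xi)-V(\eta)|^2}{\sigma e}.
\]
\item[(d)] If $\Lambda\ge\sigma$, then $1\le(\lambda(P,\Lambda)/\lambda(P,\sigma))^{p-1}\le\Lambda/\sigma$.
\end{itemize}
\end{lemma}

Finally, let $\phi\in C^2_0(B_1)$ and $\phi_r=r^{-n}\phi(\cdot/r)$. By \eqref{eq}, the spatial convolution $\nabla u*\phi_r$ is absolutely continuous in time, and
\begin{equation}\label{eq:time}
|\partial_t(\nabla u*\phi_r)(x,t)|\le c\|\phi\|_{C^2}\,r^{-2}\big(\osc(F;B_r(x))+\osc(g;B_r(x))\big)(t).
\end{equation}

\section{Decay for $p$-Caloric Functions}\label{sec:cal}

We rely on the following known result. H\"older norms refer to the parabolic distance.

\begin{theorem}\label{thm:DF}
Let $h$ be $p$-caloric in $\frac78Q_1$ with $\int_{\frac78Q_1}|\nabla h|^p\le K$. If $p\le\frac{2n}{n+2}$, assume also that $\int_{\frac78Q_1}|h|^\ell\le K$ for some $\ell>\frac{n(2-p)}p$. Then $\|\nabla h\|_{C^\beta(\frac34Q_1)}\le c$, where $\beta=\beta(n,N,p)\in(0,1)$ and $c=c(n,N,p,\ell,K)$.
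\end{theorem}

For $p>\frac{2n}{n+2}$ this is due to DiBenedetto and Friedman \cite{DF}; see \cite[Ch.~VIII, IX]{DiB}. For smaller $p$, the $L^\ell$ bound gives a local bound for $h$ (\cite[Ch.~VIII]{DiB}, \cite{BDGL}). The gradient estimate for bounded solutions holds for all $p>1$ \cite{BDGLS}.

We fix $\alpha=\frac12\beta\min\{1,p-1\}$. Part (a) of the next statement is a variant of \cite[Theorem~3.2]{Sch}.

\begin{proposition}\label{pro:cal}
Let $h$ be as in Theorem~\ref{thm:DF}. Let $|P|+e=1$, $e>0$, and $\int_{\frac78Q_1}|\nabla h-P|\le Ke$.
\begin{itemize}
\item[(a)] On $\frac12Q_1$ we have $|\nabla h-P|\le ce$ and $[A(\nabla h)]_{C^{2\alpha}}\le ce$.
\item[(b)] For $q\ge p'$ and $|y|\le\frac1{16}$ we have $\int_{\frac14Q_1}|\delta_yA(\nabla h)|^q\le ce^q|y|^{qs_q}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $v=h-Px$. We claim that $\|\nabla v\|_{C^\beta(\frac12Q_1)}\le ce$. By Theorem~\ref{thm:DF}, $\nabla v$ is bounded in $C^\beta(\frac34Q_1)$. Interpolating with the $L^1$ bound, we find $e_0\in(0,\frac14)$ such that $e\le e_0$ implies $|\nabla v|\le\frac14$ on $\frac34Q_1$. If $e>e_0$, the claim is already proved. If $e\le e_0$, then
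\[
\partial_tv=\dv(\mathbb B\nabla v),\qquad\mathbb B=\int_0^1DA(P+s\nabla v)\,ds,
\]
and $\mathbb B$ is uniformly elliptic and bounded in $C^\beta(\frac34Q_1)$. The interior Schauder estimate for linear systems (see \cite{Schl}; the exponent on the right is lowered to $1$ by the usual interpolation) gives
\[
\|\nabla v\|_{C^\beta(\frac12Q_1)}\le c\|\nabla v\|_{L^1(\frac34Q_1)}\le ce .
\]
This proves the claim, and (a) follows from Lemma~\ref{lem:alg}(c).

For (b) let $G=A(\nabla h)-A(P)$. Then $|G|\le ce$ on $\frac12Q_1$, and $\partial_t\delta_yv=\dv\delta_yG$. Take a cut-off function $\zeta$ for $\frac14Q_1\subset\frac38Q_1$ and test with $\zeta^2\delta_yv$. Since $|\delta_yv|\le ce|y|$, we obtain
\[
X:=\int\zeta^2|\delta_yV(\nabla h)|^2\le ce^2|y|^2+c\Big|\int\delta_yG\cdot(\delta_yv\otimes\nabla\zeta^2)\Big| .
\]
If $p\ge2$, then $|\delta_yG|\le c|\delta_yV(\nabla h)|$, so the last term is at most $ce|y|X^{1/2}$. If $p<2$, then $|\delta_y\nabla v|\le c|\delta_yV(\nabla h)|$. In this case we move the difference from $G$ to the other factor, and bound the last term by
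\[
ce|y|\int|\nabla(\delta_yv\otimes\nabla\zeta^2)|\le ce|y|\big(e|y|+X^{1/2}\big).
\]
In both cases $X\le ce^2|y|^2$. By Lemma~\ref{lem:alg}(c),
\[
\int_{\frac14Q_1}|\delta_yA(\nabla h)|^{\bar q}\le ce^{\bar q}|y|^2 .
\]
For $q\ge\bar q$, combine this with $|\delta_yA(\nabla h)|\le ce|y|^\alpha$. If $q<\bar q$, then $\bar q=2$ and $s_q=1$, and H\"older's inequality applies.
\end{proof}

\section{A BMO Result for $1<p<\infty$}\label{sec:bmo}

In this section $q$ is admissible.

\subsection{Finding a scaled family of time intervals}

In the application of the next lemma, $P(t)$ is a mean of $\nabla u(t)$ over the unit ball and $f(t)^{1/q}$ measures the oscillation of $F(t)$ and $g(t)$. Neighboring intervals may have very different lengths, and the intervals $J_j$ need not have bounded overlap. Nevertheless (d) holds.

\begin{lemma}\label{lem:cover}
Let $f\in L^1(I)$ be positive and locally bounded away from zero. Let $P:I\to\R^{N\times n}$ be locally absolutely continuous with $|P'|\le Kf^{1/q}$. For every compact $I_0\subset I$ there are finitely many $t_j\in I$ and $\sigma_j>0$ such that, with
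\[
P_j=P(t_j),\quad e_j=e(P_j,\sigma_j),\quad\tau_j=e_j/\sigma_j,\quad J_j=(t_j-\tau_j,t_j+\tau_j)\cap I,
\]
the following holds.
\begin{itemize}
\item[(a)] $\fint_{J_j}f\le\sigma_j^q$.
\item[(b)] $|P(t)-P_j|\le ce_j$ for $t\in J_j$.
\item[(c)] The intervals $I_j=(t_j-\frac{\tau_j}{16},t_j+\frac{\tau_j}{16})\cap I$ cover $I_0$.
\item[(d)] $\sum_j\sigma_j^q\tau_j\le c\int_If$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $t\in I$. For $\sigma>0$ let $e=e(P(t),\sigma)$, $\tau=e/\sigma$ and $J=(t-\tau,t+\tau)\cap I$. As $\sigma\to\infty$, the quantity $\sigma^q\tau=\sigma^{q-1}e$ tends to infinity, while $\int_Jf$ stays bounded. As $\sigma\to0$, both $\sigma^q$ and $\sigma^q\tau$ tend to zero, while $\int_Jf\ge c_t\min\{1,\tau\}$ with $c_t>0$. By continuity there is $\sigma=\sigma(t)$ with
\begin{equation}\label{eq:mass}
\int_Jf=\sigma^q\tau .
\end{equation}
This gives (a). Then (b) follows from $\int_J|P'|\le2K\tau\sigma=2Ke$. By compactness we find finitely many $t_j$ with (c). After discarding redundant intervals, each point lies in at most two of the $I_j$.

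To prove (d), go through the indices in order of decreasing $e_j$, and select an index if its interval $J_j$ is disjoint from those selected before. Every $j$ can then be assigned to a selected $i$ with $J_j\cap J_i\ne\emptyset$ and $e_j\le e_i$. By \eqref{eq:mass} and disjointness, it suffices to show that
\[
\sum_{j\text{ assigned to }i}\sigma_j^q\tau_j\le c\,\sigma_i^q\tau_i .
\]
For such $j$, (b) gives $|P_j-P_i|\le ce_i$. Hence
\[
\sigma_j\le(|P_j|+e_i)^{p-2}e_i\le c\sigma_i .
\]
The intervals $I_j$ with $\tau_j\le\tau_i$ lie within distance $3\tau_i$ of $t_i$ and overlap at most twice. So their lengths sum to at most $c\tau_i$, and they contribute at most $c\sigma_i^q\tau_i$. For the same reason, for each $l\ge0$ there are at most $c$ indices $j$ with $2^l\tau_i<\tau_j\le2^{l+1}\tau_i$. Each of them satisfies
\[
\sigma_j^q\tau_j=e_j^q\tau_j^{1-q}\le2^{-l(q-1)}e_i^q\tau_i^{1-q}=2^{-l(q-1)}\sigma_i^q\tau_i .
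\]
Since $q>1$, we can sum over $l$.
\end{proof}

\subsection{Comparison}

Let $u$ be a solution on $Q=Q_r(z;P,\sigma)$, and assume that for some $\delta\in(0,1]$
\begin{equation}\label{eq:hyp}
\fint_Q|F-A(P)|^q\le(K\sigma)^q,\qquad\fint_Q|g|^q\le(\delta\sigma)^q .
\end{equation}
Let $h$ be the $p$-caloric function in $Q$ that agree with $u$ on the parabolic boundary. Put $\vartheta=\min\{p-1,\frac1{p-1}\}$.

\begin{lemma}\label{lem:comp}
After the scaling \eqref{eq:scale} and subtraction of a constant, $h$ satisfies the assumptions of Proposition~\ref{pro:cal}, with a constant depending only on $n,N,p,q,K$. Moreover,
\begin{equation}\label{eq:L1}
\fint_{\frac12Q}|F-A(\nabla h)|\le c\delta^\vartheta\sigma .
\end{equation}
If $p\ge2$, then also $\fint_Q|F-A(\nabla h)|^{p'}\le c\delta^\vartheta\sigma^{p'}$.
\end{lemma}

\begin{proof}
We may assume that $Q=Q_1$, $|P|+e=1$ and $\sigma=e$. Norms are taken over $Q$. Let $w=h-u$. Testing the difference of the systems with $w$ gives
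\begin{equation}\label{eq:energy}
\|V(\nabla u)-V(\nabla h)\|_2^2\le c\|g\|_{p'}\|\nabla w\|_p .
\end{equation}
Since $\|\nabla u\|_p\le c$, it follows that $\|\nabla h\|_p\le c$. By Lemma~\ref{lem:alg}(a), $\|\nabla u-P\|_1\le ce$.

\emph{Case $p\ge2$.} By \eqref{eq:hammer}, \eqref{eq:hyp} and \eqref{eq:energy},
\[
\|\nabla w\|_p^p\le c(\delta\sigma)^{p'},\qquad\|\nabla u-P\|_p^p\le c\sigma^{p'} .
\]
Suppose first that $P\ne0$. Then
\[
\partial_tw-\dv(DA(P)\nabla w)=\dv(E+g),\qquad E=A(\nabla h)-F-DA(P)\nabla w .
\]
The eigenvalues of $|P|^{2-p}DA(P)$ lie in $[1,p-1]$, and $|P|^{p-2}\le1$. We rescale time by $|P|^{p-2}$ and apply the $L^{p'}$ estimate for linear systems with constant coefficients and zero initial and boundary values (see \cite{DK}). This gives
\begin{equation}\label{eq:lin}
|P|^{p-2}\|\nabla w\|_{p'}\le c\|E\|_{p'}+c\delta\sigma .
\end{equation}
Let $\kappa\in(0,\frac12)$, and let $U$ be the set where $|\nabla u-P|+|\nabla w|\le\kappa|P|$. On $U$,
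\[
|E|\le c\kappa|P|^{p-2}|\nabla w|,\qquad|F-A(\nabla h)|\le c|P|^{p-2}|\nabla w| .
\]
We fix $\kappa$ so small that the part of $E$ on $U$ is absorbed in \eqref{eq:lin}. Outside $U$, both $|E|$ and $|F-A(\nabla h)|$ are at most $cm^{p-2}|\nabla w|$, where $m=|\nabla u-P|+|\nabla w|$. By H\"older's inequality,
\[
\|m^{p-2}\nabla w\|_{p'}\le\|m\|_p^{p-2}\|\nabla w\|_p\le c\delta^{\frac1{p-1}}\sigma .
\]
Hence $\|F-A(\nabla h)\|_{p'}\le c\delta^\vartheta\sigma$. If $P=0$, the last display gives this directly. Lemma~\ref{lem:alg}(a) now yields $\|\nabla h-P\|_1\le ce$, which completes this case.

\emph{Case $p<2$.} By \eqref{eq:hammer} and H\"older's inequality,
\[
\|\nabla w\|_p^2\le c\big(\|\nabla u\|_p+\|\nabla h\|_p\big)^{2-p}\|V(\nabla u)-V(\nabla h)\|_2^2 .
\]
So \eqref{eq:energy} gives $\|\nabla w\|_p\le c\delta e$, and hence $\|\nabla h-P\|_1\le ce$.

If $p\le\frac{2n}{n+2}$, we must also bound $h$ in $L^\ell$. We take $\ell=2q/p'>\frac{n(2-p)}p\ge2$ and write $|\xi|_L=\min\{|\xi|,L\}$. The matrix $\Theta=\nabla(|w|_L^{\ell-2}w)$ satisfies
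\[
\Theta\cdot\nabla w\ge|w|_L^{\ell-2}|\nabla w|^2,\qquad|\Theta|\le c|w|_L^{\ell-2}|\nabla w| .
\]
Distinguishing whether or not $|\nabla w|$ exceeds a large multiple of $|\nabla u|$, we get
\[
A(\nabla h)\cdot\Theta\ge|w|_L^{\ell-2}\big(c^{-1}|\nabla w|^p-c|\nabla u|^p\big).
\]
Therefore testing the system for $w$ with $|w|_L^{\ell-2}w$ yields
\[
\sup_t\int_{B_1}|w|_L^\ell\le c\int_Q(|F|^{p'}+|g|^{p'})|w|_L^{\ell-2}\le c\Big(\int_Q|w|_L^\ell\Big)^{1-2/\ell}.
\]
Letting $L\to\infty$ we obtain $\sup_t\|w(t)\|_{L^\ell(B_1)}\le c$.

Choose $t_0\in(-1,-\frac78)$ with $\|\nabla u(t_0)\|_{L^{(p-1)q}(B_1)}\le c$. Since $(p-1)q>\frac{n(2-p)}2$, the space $W^{1,(p-1)q}(B_1)$ embeds into $L^\ell(B_1)$. After subtracting a constant we thus have $\|h(t_0)\|_{L^\ell(B_1)}\le c$. Let $\zeta(x)$ be a cut-off function for $B_{7/8}\subset B_1$, let $k=\frac{p\ell}{2-p}$, and put
\[
\Phi(\xi)=\int_0^{|\xi|}\min\{s,L\}^{\ell-2}s\,ds\sim|\xi|_L^{\ell-2}|\xi|^2 .
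\]
Testing the system for $h$ with $\zeta^k|h|_L^{\ell-2}h$ gives
\[
\frac d{dt}\int\zeta^k\Phi(h)\le c\int\zeta^{k-p}|h|_L^{\ell-2}|h|^p\le c\int\zeta^k\Phi(h)+c .
\]
In the last step we distinguished whether or not $\zeta^p|h|^{2-p}\ge1$. Gronwall's lemma and $L\to\infty$ give $\int_{\frac78Q_1}|h|^\ell\le c$.

So for every $p<2$ Proposition~\ref{pro:cal} applies, and $|\nabla h-P|\le ce$ on $\frac12Q$. If $e$ is small, then $|\nabla h|\ge\frac12$ there, and $|F-A(\nabla h)|\le c|\nabla w|$. Otherwise $e\sim1$, and we use $|F-A(\nabla h)|\le c|\nabla w|^{p-1}$. In both cases \eqref{eq:L1} follows.
\end{proof}

For the iteration we need the same exponent in the conclusion as in the hypothesis.

\begin{proposition}\label{pro:comp}
Under \eqref{eq:hyp} we have $\fint_{\frac12Q}|F-A(\nabla h)|^q\le c\delta^\vartheta\sigma^q$.
\end{proposition}

\begin{proof}
The case $q=p'$, $p\ge2$ is contained in Lemma~\ref{lem:comp}. Otherwise fix $q_0\in(q_*,q)$, and normalize $Q=Q_1$, $|P|+e=1$. Put
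\[
H=|F-A(P)|,\qquad G=H^{q_0}+(|g|/\delta)^{q_0},\qquad\text{so that }\int_QG^{q/q_0}\le c\sigma^q .
\]
Let $\Lambda\ge\sigma$, $\lambda=\lambda(P,\Lambda)\ge1$ and $\rho_0=\frac12\min\{1,\lambda^{(p-2)/2}\}$. For $z\in\frac12Q$ and $\rho\in[\frac{\rho_0}{10},\rho_0]$ we have $Q^\lambda_\rho(z)\subset Q$. By \eqref{eq:fit} and Lemma~\ref{lem:alg}(d),
\[
\fint_{Q^\lambda_\rho(z)}G\le c\lambda^\mu\sigma^{q_0}\le c\Big(\frac\Lambda\sigma\Big)^{\frac\mu{p-1}}\sigma^{q_0}.
\]
Since $\frac\mu{p-1}<q_0$, the right-hand side is less than $\Lambda^{q_0}$ if $\Lambda\ge K_0\sigma$. Here $K_0$ does not depend on $\delta$.

Fix $\Lambda\ge K_0\sigma$. For almost every $z\in\frac12Q$ with $H(z)>\Lambda$, there is a largest $\rho<\frac{\rho_0}{10}$ for which the mean of $G$ over $Q^\lambda_\rho(z)$ equals $\Lambda^{q_0}$. These cylinders are balls of one fixed metric. By Vitali's lemma there are disjoint ones $\mathcal Q_i$ such that the $5\mathcal Q_i$ cover almost all of $\frac12Q\cap\{H>\Lambda\}$, and
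\[
\fint_{\mathcal Q_i}G=\Lambda^{q_0},\qquad\fint_{10\mathcal Q_i}G\le\Lambda^{q_0}.
\]
So \eqref{eq:hyp} holds on $10\mathcal Q_i$ with $(\Lambda,q_0,1)$ in place of $(\sigma,q,K)$. Let $h_i$ be the comparison function on $10\mathcal Q_i$. By Lemma~\ref{lem:comp} and Proposition~\ref{pro:cal}(a), $|A(\nabla h_i)-A(P)|\le c\Lambda$ on $5\mathcal Q_i$. Hence, for a constant $K_1\ge1$, Chebyshev's inequality and \eqref{eq:L1} give
\[
|5\mathcal Q_i\cap\{H>K_1\Lambda\}|\le c\delta^\vartheta|\mathcal Q_i|\le\frac{c\delta^\vartheta}{\Lambda^{q_0}}\int_{\mathcal Q_i\cap\{2G>\Lambda^{q_0}\}}G .
\]
We sum over $i$, multiply by $\Lambda^{q-1}$ and integrate over $\Lambda>K_0\sigma$. With $K_2=2K_0K_1$ this yields
\[
\int_{\frac12Q\cap\{H>K_2\sigma\}}H^q\le c\delta^\vartheta\int_QG^{q/q_0}\le c\delta^\vartheta\sigma^q .
\]
On $\frac12Q$ we have $|A(\nabla h)-A(P)|\le c\sigma$. So $|F-A(\nabla h)|\le cH$ where $H>K_2\sigma$, and $|F-A(\nabla h)|^q\le c\sigma^{q-1}|F-A(\nabla h)|$ elsewhere. The claim now follows from \eqref{eq:L1}.
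\end{proof}

\subsection{A decay estimate integrated in time}

\begin{proposition}\label{pro:decay}
Let $B$ be a ball of radius $r$, let $u$ be a solution on $B\times I$, and let $\theta\in(0,\frac1{16}]$. Then for $|y|\le\theta r$
\begin{align}
\Osc(F;\theta B)&\le c\,\theta^{2\alpha}\Osc(F;B)+c_\theta\Osc(g;B),\label{eq:dec1}\\
\Big(\int_I\fint_{\frac14B}|\delta_yF|^q\Big)^{1/q}&\le c\,\theta^{s_q}\Osc(F;B)+c_\theta\Osc(g;B),\label{eq:dec2}
\end{align}
where $c$ does not depend on $\theta$.
\end{proposition}

\begin{proof}
We may assume that $B=B_1$, that $\langle g(t)\rangle_B=0$, and that the right-hand sides are finite. Fix $\phi\in C^2_0(B_1)$ with $\int\phi=1$. For $\delta,\varepsilon\in(0,1]$ put
\[
P(t)=(\nabla u*\phi)(0,t),\qquad a=\osc(F;B),\qquad f=a^q+\delta^{-q}\osc(g;B)^q+\varepsilon\exp(t-T).
\]
By \eqref{eq:time}, $|P'|\le cf^{1/q}$ with $c$ independent of $\delta$. So Lemma~\ref{lem:cover} applies to any compact $I_0\subset I$.

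Let $\tilde P(t)=A^{-1}(\langle F(t)\rangle_B)$. If $a(t)>0$, then Lemma~\ref{lem:alg}(a) gives $|P(t)-\tilde P(t)|\le ce(\tilde P(t),a(t))$. By Lemma~\ref{lem:alg}(b),
\[
|A(P(t))-\langle F(t)\rangle_B|\le ca(t),
\]
and this is trivial if $a(t)=0$. By Lemmas~\ref{lem:cover}(b) and~\ref{lem:alg}(b), $|A(P(t))-A(P_j)|\le c\sigma_j$ on $J_j$. Together with Lemma~\ref{lem:cover}(a), this shows that \eqref{eq:hyp} holds on
\[
\mathcal Q_j=B\times J_j=Q_1((0,t_j);P_j,\sigma_j),
\]
with $K=K(n,N,p,q)$. Note that $\frac14\mathcal Q_j=\frac14B\times I_j$. We write $F=A(\nabla h_j)+(F-A(\nabla h_j))$, with $h_j$ the comparison function on $\mathcal Q_j$. Propositions~\ref{pro:cal} and~\ref{pro:comp} give
\begin{align*}
\int_{I_j}\osc(F;\theta B)^q\,dt&\le c\big(\theta^{2\alpha q}+\theta^{-n}\delta^\vartheta\big)\sigma_j^q\tau_j,\\
\int_{I_j}\fint_{\frac14B}|\delta_yF|^q&\le c\big(\theta^{qs_q}+\delta^\vartheta\big)\sigma_j^q\tau_j .
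\end{align*}
Choose $\delta$ with $\delta^\vartheta=\theta^{n+q}$ and sum over $j$, using Lemma~\ref{lem:cover}(c),(d). Then let $I_0$ exhaust $I$ and let $\varepsilon\to0$.
\end{proof}

\subsection{Main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\theta$ with $c\theta^{2\alpha}\le\theta^\alpha$ in \eqref{eq:dec1}, and put $\rho_k=\theta^kR/2$. Iteration gives
\[
\Osc(F;B_{\rho_k})\le\theta^{k\alpha}\Osc(F;B_{\rho_0})+c\sum_{j<k}\theta^{(k-j)\alpha}\Osc(g;B_{\rho_j}).
\]
Oscillations over a ball are controlled by those over any larger concentric ball of comparable radius. In particular,
\[
\Osc(g;B_{\rho_j})\le c\int_{\rho_j}^{2\rho_j}\Osc(g;B_\rho)\,\frac{d\rho}\rho .
\]
This proves \eqref{eq:main} for $\rho_{k+1}<r\le\rho_k$, and for $r>\rho_0$ it is trivial. If $F\in L^q(\R^n\times I)$, then $\Osc(F;B_R)\to0$ as $R\to\infty$, and \eqref{eq:sharp} follows.
\end{proof}

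For a non-decreasing weight $\omega$ put
\[
\|f\|_{\BMO_\omega(B;L^q(I))}=\sup_{B_r(x)\subset B}\frac{\Osc(f;B_r(x))}{\omega(r)} .
\]

\begin{corollary}\label{cor:bmo}
Let $u$ be a solution on $B_R\times I$.
\begin{itemize}
\item[(a)] If $\omega(r)r^{-\gamma}$ is non-increasing for some $\gamma\in[0,\alpha)$, for instance if $\omega\equiv1$, then
\[
\|F\|_{\BMO_\omega(B_{R/2};L^q(I))}\le c_\gamma\|g\|_{\BMO_\omega(B_R;L^q(I))}+\frac{c_\gamma}{\omega(R)}\Osc(F;B_R).
\]
\item[(b)] For almost every $x\in B_{R/2}$,
\[
\|F(x,\cdot)\|_{L^q(I)}\le c\int_0^{R/2}\Osc(g;B_\rho(x))\frac{d\rho}\rho+c\Big(\int_I\fint_{B_R}|F|^q\Big)^{1/q}.
\]
\item[(c)] If $u$ is a solution on $\R^n\times I$ and $F\in L^q(\R^n\times I)$, then for $q<m<\infty$
\[
\|F\|_{L^m(\R^n;L^q(I))}\le c_m\|g\|_{L^m(\R^n;L^q(I))}.
\]
\end{itemize}
\end{corollary}

\begin{proof}
For (a), apply \eqref{eq:main} on $B_{R/2}(x)$. For (b), sum \eqref{eq:main} over dyadic radii; the means of $F$ over $B_r(x)$ converge to $F(x,\cdot)$ in $L^q(I)$ for almost every $x$. For (c), the sharp maximal function of $x\mapsto\|F(x,\cdot)\|_{L^q(I)}$ is at most $2M_q^\sharp F$. So (c) follows from \eqref{eq:sharp}, the Fefferman--Stein inequality \cite{FS}, and the maximal theorem in $L^{m/q}$.
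\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
Let $R=1$, $\eta\in(0,\frac1{32}]$ and $r_k=\eta^k/8$. Let $U_0=B_1$, and let $U_{k+1}$ be the ball concentric with $U_k$ whose radius is smaller by $r_k$. All $U_k$ contain $B_{1/2}$. Put
\[
D_k(f)=r_k^{-n}\int_I\iint_{\{x,y\in U_k,\ |x-y|<r_k\}}|f(x,t)-f(y,t)|^q\,dx\,dy\,dt .
\]
Apply \eqref{eq:dec2} with $\theta=2\eta$ on the balls $B_{r_k/2}(x_0)$ with $x_0\in U_{k+1}+B_{r_k/8}$. These balls lie in $U_k$. Take $q$-th powers, integrate in $x_0$, and average over $|y|<r_{k+1}$. This gives
\[
D_{k+1}(F)\le c\eta^{qs_q}D_k(F)+c_\eta D_k(g).
\]
Fix $\eta$ with $c\eta^{q(s_q-s)}\le\frac12$. Multiply by $r_{k+1}^{-sq}$, sum over finitely many $k$, and absorb. In the limit,
\[
\sum_kr_k^{-sq}D_k(F)\le cD_0(F)+c\sum_kr_k^{-sq}D_k(g)\le c\Osc(F;B_1)^q+c[g]^q_{s,q;B_1}.
\]
Finally, $[F]^q_{s,q;B_{1/2}}\le c\sum_kr_k^{-sq}D_k(F)+c\Osc(F;B_1)^q$.
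\end{proof}

Theorem~\ref{thm:zyg} follows from a more general estimate, which is pointwise in space and time. Its proof uses a nested sequence of cylinders, as in \cite{Sch}, but measures all oscillations at the level of the flux.

\begin{theorem}\label{thm:fixed}
There is $\gamma_0(n,N,p,q)>0$ with the following property. Let $u$ be a solution on $Q=Q^\lambda_R(z)$, $z=(x,t)$, with $\fint_Q|F|^q\le\lambda^{(p-1)q}$. Let $\omega$ be non-decreasing with $\omega(R)=1$, and let $\omega(r)r^{-\gamma_0}$ be non-increasing. Assume that
\[
\Big(\fint_J\osc(g;B_r(x))^q\Big)^{1/q}\le\lambda^{p-1}\omega(r)\qquad\text{whenever }t\in J\text{ and }B_r(x)\times J\subset Q .
\]
Then, for all $r\le R$ and all $\phi,\psi\in C^2_0(B_1)$ with integral $1$ and $C^2$ norm at most $K$,
\begin{equation}\label{eq:kernel}
|A(\nabla u*\phi_r)(z)-A(\nabla u*\psi_r)(z)|\le c\lambda^{p-1}\omega(r).
\end{equation}
\end{theorem}

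\begin{proof}
We fix $\theta$, $\delta$ and $M\ge1/\delta$ below, and define $\gamma_0$ by $\theta^{\gamma_0}=\frac12$. Put
\[
r_0=R\min\{1,M^{\frac{p-2}{2(p-1)}}\},\qquad r_k=\theta^kr_0,\qquad\sigma_k=M\lambda^{p-1}\frac{\omega(r_k)}{\omega(r_0)} .
\]
Then $\frac12\sigma_k\le\sigma_{k+1}\le\sigma_k$ and $\lambda^{p-1}\omega(r_k)\le\delta\sigma_k$. We construct matrices $P_k$ such that $\mathcal Q_k=Q_{r_k}(z;P_k,\sigma_k)\subset Q$ and
\begin{equation}\label{eq:ind}
\fint_{\mathcal Q_k}|F-A(P_k)|^q\le\sigma_k^q .
\end{equation}
For $k=0$ take $P_0=0$. By \eqref{eq:fit} and $\mu<(p-1)q$, \eqref{eq:ind} holds if $M$ is large.

Given $P_k$, subtract from $g$ its means over $B_{r_k}(x)$. Then \eqref{eq:hyp} holds on $\mathcal Q_k$ with constant $1$. Let $h$ be the comparison function, and set $P_{k+1}=\nabla h(z)$ and $e_k=e(P_k,\sigma_k)$. By Proposition~\ref{pro:cal}(a), $|P_{k+1}-P_k|\le ce_k$, so $e_{k+1}\sim e_k$ by Lemma~\ref{lem:alg}(b). Hence, for small $\theta$,
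\[
\mathcal Q_{k+1}\subset c\theta\mathcal Q_k\subset\tfrac12\mathcal Q_k,\qquad|\mathcal Q_k|\le c\theta^{-n-2}|\mathcal Q_{k+1}| .
\]
Propositions~\ref{pro:cal}(a) and~\ref{pro:comp} give
\[
\fint_{\mathcal Q_{k+1}}|F-A(P_{k+1})|^q\le c\big(\theta^{2\alpha q}+\theta^{-n-2}\delta^\vartheta\big)\sigma_k^q .
\]
We choose first $\theta$ and then $\delta$ so that the right-hand side is at most $(\sigma_k/2)^q$. Then we fix $M$. This proves \eqref{eq:ind}.

Let $r_{k+1}<r\le r_k$. By \eqref{eq:ind} and Lemma~\ref{lem:alg}(a), the time average of $|(\nabla u*\phi_r)(x,\cdot)-P_k|$ over $\mathcal Q_k$ is at most $ce_k$. The height of $\mathcal Q_k$ is at most $2r_k^2e_k/\sigma_k$. So, by \eqref{eq:time}, the variation of $(\nabla u*\phi_r)(x,\cdot)$ over this time interval is also at most $ce_k$. Thus $|(\nabla u*\phi_r)(z)-P_k|\le ce_k$, and
\[
|A(\nabla u*\phi_r)(z)-A(P_k)|\le c\sigma_k\le c\lambda^{p-1}\omega(r).
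\]
The same holds for $\psi$, which gives \eqref{eq:kernel}. For $r_0<r\le R$, the same argument on $Q$ with $P=0$ bounds both terms in \eqref{eq:kernel} by $c\lambda^{p-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zyg}]
In (a) take $\omega\equiv1$ and use the John--Nirenberg inequality. In (c) take $\omega(r)=r^\gamma$. In (b) take
\[
\omega(r)=\sup_{\rho\le1}\min\{1,r/\rho\}^{\gamma_0}\omega_0(\rho),
\]
where $\omega_0>0$ is a modulus of continuity of $g$; then $\omega$ is again a Dini modulus. By \eqref{eq:fit} and $\mu<(p-1)q$, for each compact set there are a large $\lambda$ and a small $R$ such that Theorem~\ref{thm:fixed} applies at all of its points, with the weight $\omega/\omega(R)$. From now on, constants may depend on $\lambda$, $R$ and $\omega(R)$.

Let $\zeta$ be an even mollifier and $u_r=u*\zeta_r$. Applying \eqref{eq:kernel} to dilates and translates of $\zeta$, we get
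\begin{equation}\label{eq:incr}
|A(\nabla u_r)(x,t)-A(\nabla u_\rho)(y,t)|\le c\,\omega(r)\qquad\text{for }\tfrac r2\le\rho\le r,\ |x-y|\le r .
\end{equation}
In cases (b) and (c), summing over dyadic radii shows that the continuous functions $A(\nabla u_r)$ converge uniformly as $r\to0$. Their limit is $F$, and
\[
|F(x,t)-F(y,t)|\le c\int_0^{|x-y|}\omega(\rho)\,\frac{d\rho}\rho .
\]
This proves (b) and (c).

In case (a), \eqref{eq:incr} gives $|A(\nabla u_r)|\le c|\log r|$ for small $r$. Hence
\[
e(\nabla u_r,1)\le c\,L(r),\qquad L(r)=|\log r|^{\frac{(2-p)_+}{p-1}} .
\]
The components of $\partial_ru_r$ and $r\nabla^2u_r$ are sums of components of $\nabla u*\Theta_r$, with $\Theta(y)=-y_i\zeta(y)$ or $\Theta=\partial_i\zeta$. These kernels have integral zero. So \eqref{eq:kernel} with $\phi=\zeta+\Theta$ and $\psi=\zeta$, together with Lemma~\ref{lem:alg}(a), gives
\[
|\partial_ru_r|+r|\nabla^2u_r|\le cL(r).
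\]
In particular $|u-u_r|\le crL(r)$. For $r=|y|$, the second difference in (a) is at most $4\sup|u-u_r|+r^2\sup|\nabla^2u_r|\le crL(r)$.

For optimality let $p<2$ and $N=1$. Near the origin take $u(x,t)=U(x_1)$ with
\[
U'(s)=\big(|\log|s||+\operatorname{sign}s\big)^{1/(p-1)} .
\]
This is a solution with $g=A(\nabla u)\in L^\infty(\BMO)$, and $U(s)-2U(0)+U(-s)\sim sL(s)$ as $s\downarrow0$.
\end{proof}

\begin{remark}\label{rem:init}
Theorems~\ref{thm:main} and~\ref{thm:diff} also give estimates for solutions on $(0,T)$ that do not start from zero. If $u(0)=u_0\in W^{1,p}$ and $u_0=\dv U_0$ with $U_0\in L^{p'}$, extend the solution to $t<0$ by
\[
u=(1+t)_+u_0,\qquad g=A(\nabla u)-\chi_{(-1,0)}(t)\,U_0 .
\]
The estimates then hold with additional terms that measure $A(\nabla u_0)$ and $U_0$ in the same way as $g$.

If no initial condition is given, one can use the homogeneity of the system, as in \cite{BC}. Write $u=\dv U$ with $U\in L^{p'}$, and take $k$ large. Then $t^ku$ solves \eqref{eq} in the time variable $s$ given by $ds=t^{k(2-p)}dt$, with datum $t^{k(p-1)}(g-kU/t)$. For $p>2$ the new time interval is unbounded below, and for $p\le2$ the new solution starts from zero. So the estimates hold on $(0,T)$ with $g$ replaced by $g-kU/t$ and $dt$ replaced by $t^{k((p-1)q+2-p)}dt$.
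\end{remark}

\appendix
\section{Proof of Lemma~\ref{lem:alg}}

Let $\varphi(s)=(|P|+s)^{p-2}s$, so that $\varphi(e)=\sigma$. The quotient $s\varphi'(s)/\varphi(s)$ lies between $\min\{1,p-1\}$ and $\max\{1,p-1\}$. By \eqref{eq:hammer}, $|A(\xi)-A(P)|\sim\varphi(|\xi-P|)$. Since $1/\min\{1,p-1\}\le p'$, this gives (a) and the first part of (b). If $|\xi-P|\le Ke$, then $|\xi|+e\sim|P|+e$. So $(|\xi|+e)^{p-2}e\sim\sigma\sim\sigma'$, which gives the second part of (b).

For (c) let $\lambda=|P|+e$, so that $\sigma=\lambda^{p-2}e$. If $p\ge2$, use
\[
|A(\xi)-A(\eta)|\le c\lambda^{p-2}|\xi-\eta|,\qquad|A(\xi)-A(\eta)|^2\le c\lambda^{p-2}|V(\xi)-V(\eta)|^2 .
\]
If $p<2$ and $2Ke\le|P|$, then $|\xi|\sim|\eta|\sim\lambda$, so these two bounds remain true. They imply (c) because $|\xi-\eta|\le2Ke$. If $p<2$ and $2Ke>|P|$, then $\sigma\sim e^{p-1}$, and we use
\[
|A(\xi)-A(\eta)|\le c|\xi-\eta|^{p-1},\qquad|A(\xi)-A(\eta)|^{p'}\le c|V(\xi)-V(\eta)|^2 .
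\]

For (d) let $e'=e(P,\Lambda)\ge e$ and $\lambda'=|P|+e'$. Then $e'/e\ge\lambda'/\lambda\ge1$, and therefore $\Lambda/\sigma=(\lambda'/\lambda)^{p-2}e'/e\ge(\lambda'/\lambda)^{p-1}$. \qed

\end{document}
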